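\documentclass[12pt,a4paper]{article}

\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\a}{\alpha}
\renewcommand{\d}{\delta}
\renewcommand{\l}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{On the modulus of continuity of wild involutions of the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}

We study the Gap Conjecture of Freedman and Starbird, which predicts that a wild action of a finite group on a $3$-manifold stretches distances exponentially. Our main result is that this stretching can fail at arbitrarily small scales: there is a wild involution of $S^3$ that, for a sequence of values $\e\to 0$, sends any two points at distance $\exp(-\e^{-1/2}\log^2\e)$ to points at distance at most $\e$. Hence the conjecture is false if its hypothesis is imposed only along a sequence of scales. In the opposite direction, we prove that every reflection of $S^3$ that is H\"older continuous of exponent $\a>\sqrt{2/3}$ is tame. We do not settle the conjecture when its hypothesis is imposed at all scales.

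\section{Introduction}

The question studied in this paper is how regular a wild involution of $S^3$ can be. An involution is \emph{tame} if it is topologically conjugate to a smooth one, and \emph{wild} otherwise. The first wild involution was found by Bing \cite{Bing52}; others are due to Montgomery and Zippin \cite{MZ} and Alford \cite{Alford}. Given a homeomorphism $\s$, let $\d_\s(\e)$ be the largest $\d$ such that $|x-y|\leq\d$ implies $|\s x-\s y|\leq\e$, and put
\[
 \l_\s(\e):=\log\frac{1}{\d_\s(\e)} .
\]
Thus $\s$ is H\"older continuous when $\l_\s(\e)=O(\log\frac1\e)$.

Freedman and Starbird \cite{FS} proved that every conjugate $\s$ of Bing's involution satisfies $\l_\s(\e)\geq\e^{-1}\log^{-1-\eta}\frac1\e$ along a sequence $\e\to0$, for each $\eta>0$. They point out that Bing's construction and its known alternatives have $\l_\s(\e)\geq c/\e$. Their \emph{Gap Conjecture} \cite[Conjecture 1]{FS} states that an action of a finite group on a $3$-manifold is conjugate to a smooth action if all its elements have a subexponential modulus of continuity. For involutions, this is the first of the following two statements:
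\begin{align}
 &\text{every wild involution satisfies}\quad \limsup_{\e\to0}\e\,\l_\s(\e)>0; \label{eq:gap}\\
 &\text{every wild involution satisfies}\quad \liminf_{\e\to0}\e\,\l_\s(\e)>0. \label{eq:uniform}
\end{align}
The second is what the conjecture says if subexponential growth is required only along a sequence of scales.

There are few other results in the literature. Grillet proved that a periodic map of a $3$-manifold that distorts lengths by a factor of at most $1.00025$ is tame (see \cite[\S1]{FS}). Onninen and Pankka \cite{OP} constructed a wild involution in $W^{1,p}$ for all $p<2$. In dimensions $4$ and higher there are Lipschitz wild involutions \cite{FS}.

Our main result disproves \eqref{eq:uniform}, with a gain of a power.

\begin{theorem}\label{th:wild}
There exist a wild involution $\s$ of $S^3$ and a sequence $\e_k\to0$ such that
\[
 \l_\s(\e_k)\leq \e_k^{-1/2}\log^2\e_k \qquad\text{for all } k .
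\]
\end{theorem}

We have not been able to decide \eqref{eq:gap}. Our second result proves it for a range of H\"older moduli. By a \emph{reflection} we mean an involution of $S^3$ whose fixed set is a topological $2$-sphere, as is the case for Bing's.

\begin{theorem}\label{th:tame}
A reflection of $S^3$ that is H\"older continuous of exponent $\a>\sqrt{2/3}$ is conjugate to the linear one.
\end{theorem}

The method comes from Bellido and Mora-Corral \cite{BM}. They make a qualitative topological construction explicit, measure its parameters, and deduce a modulus of continuity from a bound in the supremum norm and a bound on the Lipschitz constant. We apply this to Bing's construction, from which we take the doubling of a tube and the sliding of its clasps \cite{Bing52}. As far as we know, the chain of Section \ref{se:chain} and its use in Section \ref{se:involution} are new. For Theorem \ref{th:tame} we use a piecewise affine approximation of a H\"older map at the scale dictated by its exponent, as in \cite{BM}, together with classical cut-and-paste arguments for discs (see \cite{Hempel,MY}).

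Section \ref{se:notation} fixes the notation and Section \ref{se:plan} explains the proofs. Sections \ref{se:chain}, \ref{se:torus} and \ref{se:involution} prove Theorem \ref{th:wild}. Section \ref{se:holder} proves Theorem \ref{th:tame}, and ends with comments on what remains open.

\section{Notations and definitions}\label{se:notation}

In Sections \ref{se:chain}--\ref{se:involution}, the letter $C$ denotes absolute constants, and all embeddings are piecewise smooth. A map has \emph{distortion} at most $K$ on a set if it is locally $K$-bi-Lipschitz there. We use length metrics, so a homeomorphism of distortion at most $K$ is $K$-Lipschitz.

Let $Q:=[-1,1]^2$. A \emph{tube} is an embedding of the cylinder $Q\times[0,1]$, or its image. A \emph{tangle} is a finite family of disjoint tubes in a cylinder, with their ends on the two bases. It is \emph{taut} if each base contains some ends, and both punctured bases are incompressible in the exterior of the tubes. In that case the lateral annulus of the cylinder is $\pi_1$-injective in the exterior.

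A \emph{pair of hooks} is the tangle of two unknotted tubes, one with both ends on each base, that are clasped once. The group of its exterior is free on two meridians, and the lateral curve is their commutator. So it is taut.

For an integer $L\geq1$ let $T_L:=Q\times\R/L\Z$. Its \emph{cells} are the sets $Q\times[i,i+1]$ with $i\in\Z$; the same word is used for the intervals $[i,i+1]$. We write $z$ for the last coordinate, and put $\rho_c(x,z):=(x,2c-z)$. The fixed set of $\rho_c$ consists of two discs, which cut $T_L$ into two cylinders.

A \emph{system} in $(T_L,\rho_c)$ consists of
\begin{itemize}
\item an involution $\tau=\Psi\rho_c\Psi^{-1}$, where $\Psi$ is a homeomorphism of $T_L$ that is the identity on $\p T_L$;
\item finitely many disjoint embeddings $e:T_{L'}\to \operatorname{int}T_L$, called \emph{rings}, each satisfying $\tau e=e\rho_{c'}$, where $L'$ and $c'$ depend on $e$.
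\end{itemize}
We require that the rings meet the two cylinders determined by $\tau$ in taut tangles.

Given a system, one of its rings $e$, and a system $(\tau',\{e'\})$ in $(T_{L'},\rho_{c'})$, we can replace $\tau$ by $e\tau'e^{-1}$ in the image of $e$, and replace $e$ by the rings $ee'$. We call this a \emph{refinement}. By Lemma \ref{le:taut} below, the result is again a system. If $e$ has distortion at most $K$, the Lipschitz constant of the new involution is at most
\begin{equation}\label{eq:refine}
 \max\{\Lip\tau,\ K^2\Lip\tau'\}.
\end{equation}

\section{Plan of the proofs}\label{se:plan}

Bing's involution is the limit of a sequence of refinements. Each one doubles the number of strands and shortens the rings by a bounded number of cells. A ring of $N$ cells is thus broken into short ones at a cost exponential in $N$. We reduce this cost to $\exp(C\sqrt N\log N)$ in three steps.

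\begin{description}
\item[{\it Step 1: A reversible chain.}] We perform $j$ doublings near the end of a ring. After each one we join the tubes that have been displaced by the same amount. This leaves $j+1$ tubes instead of $2^j$. Their distortion is still exponential in $j$, but only within a thin layer.

\item[{\it Step 2: Extension to the solid torus.}] From Step 1 we obtain a system whose rings are $2j$ cells shorter than the original one. Each ring has distortion $Cj$, except in two cells, where it has distortion $C^j$. These cells lie near two points that we may choose.

\item[{\it Step 3: Construction of the involution.}] We repeat Step 2 with $j\approx\sqrt N$, always choosing the two points away from the bad cells already created. The factors $C^j$ then do not multiply. A limit of these constructions is the involution of Theorem \ref{th:wild}.
\end{description}

The proof of Theorem \ref{th:tame} is independent. A small loop on one side of the fixed sphere bounds a one-parameter family of discs. We fold them onto that side and approximate them by simplicial maps. If $3\a>2/\a$, a short path ending on the fixed sphere crosses a small proportion of them. Cutting and pasting makes the discs disjoint, and then one of them stays away from the fixed sphere.

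\section{A reversible chain}\label{se:chain}

In this section we build a chain of tubes standing on a floor. In one position its first tube passes through a given arch. In another position its last tube does. In both, every tube stays close to its own feet. We start with the operations that preserve tautness.

\begin{lemma}\label{le:taut}
The following operations produce taut tangles:
\begin{enumerate}
\item replacing a tube of a taut tangle by a taut tangle inside it;
\item stacking two taut tangles along a base, if no closed component is formed.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 2 follows from van Kampen's theorem.

For part 1, let $X$ be the old exterior, $Z$ the exterior of the inserted tangle, and $A$ the annulus between them. The core of $A$ has infinite order in $H_1(X)$ and in $\pi_1(Z)$. Suppose that a new punctured base has a compressing disc $\Delta$, chosen to meet $A$ minimally. Then $\Delta\cap A$ contains no circle. Nor does it contain an arc with both ends on one component of $\p A$, for surgery along an outermost such arc would simplify $\Delta$. The intersection is not empty, since both tangles are taut.

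Hence an outermost arc of $\Delta$ cuts off a disc $\Delta_0$ whose boundary consists of a spanning arc of $A$ and an arc in a base. The disc $\Delta_0$ cannot lie in $Z$, because the two bases of the tube are disjoint. If it lies in $X$, the frontier of a neighbourhood of $A\cup\Delta_0$ in $X$ contains a disc whose boundary encircles the two ends of the tube. This compresses an old punctured base, a contradiction.
\end{proof}

Fix a two-string tangle in a ball whose four-punctured boundary sphere is incompressible in the exterior; any prime tangle \cite{Lickorish} will do. Place three of its ends on the upper base of a cylinder and one on the lower base, and add a vertical tube beside it. We call the result a \emph{joint}. It connects two of its four upper ends to each other, and carries the other two to the lower base. Vertical tubes form a taut tangle. So, by Lemma \ref{le:taut}, any tangle made of joints and vertical tubes placed side by side is taut.

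Fix $j\geq1$, and use coordinates $(x_1,x_2,z)$. The \emph{site} $i$ is the point $(i,0)\in\R^2$. Choose two small squares $f_0^0,f_0^1\subset(-\frac14,\frac14)^2$, on opposite sides of the line $x_2=0$. Their translates $f_i^0,f_i^1$ by $(i,0)$ are the \emph{feet} at the site $i$. The \emph{arch} is a fixed tube in $(-\frac14,\frac14)^2\times[0,1]$ that joins $f_0^0\times\{0\}$ to $f_0^1\times\{0\}$. Let $R_g$ be the union of the arch and $\R^2\times[-g,0]$. Its \emph{floor} is the plane $z=-g$.

Let $P:=[-4j-4,4j+4]^2$. Let $\chi_s$ be the flow of a vector field with derivative bounded by $C$, supported in the interior of $P$, and equal to $\p/\p x_1$ on $[-2j-2,2j+2]\times[-1,1]$. The distortion of $\chi_s$ is at most $\exp(C|s|)$.

\begin{proposition}\label{prop:chain}
For each $0\leq g\leq j$ there exist disjoint tubes $e_0,\ldots,e_g$ in $R_g$ and a homeomorphism $\Phi$ of $R_g$ with the following properties, where $e_i':=\Phi e_i$.
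\begin{enumerate}
\item The maps $e_i$, $e_i'$ and $\Phi$ have distortion at most $C^{g+1}$.
\item The ends of $e_i$ are the feet at the site $i$ of the floor, parametrized by similarities.
\item The tube $e_i$ lies in $\{|x_1-i|\leq2,\ |x_2|\leq1\}$, and $e_i'$ lies in $\{|x_1-i+g|\leq2,\ |x_2|\leq1\}$.
\item The map $\Phi$ is the identity on the upper boundary of $R_g$ and outside $P\times\R$. On the floor it equals $\chi_{-g}$.
\item The tubes $e_i$ are obtained from the arch by repeatedly replacing tubes by pairs of hooks and stacking taut tangles.
\end{enumerate}
\end{proposition}
\begin{proof}
For $g=0$, let $e_0$ be the arch and $\Phi$ the identity. We pass from $g$ to $g+1$ in three moves.

\emph{Spreading.} In the layer $-g-\frac12\leq z\leq-g$, extend $e_i$ by two straight legs. One goes vertically from $f_i^0$ to $f_i^0$, and the other goes from $f_i^1$ to $f_{i+1}^1$. Extend $\Phi$ by $(x,z)\mapsto(\chi_{-g-s}x,z)$, where $s$ increases linearly from $0$ to $1$ down the layer. Call the extended tubes $\tilde e_i$, and put $\tilde e_i':=\Phi\tilde e_i$. In $\tilde e_i'$ the second leg is vertical, at the site $i-g$, and the first leg goes to the site $i-g-1$. We parametrize so that the first leg corresponds to $Q\times[0,\frac14]$ and the second to $Q\times[\frac34,1]$.

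\emph{Doubling.} Fix a pair of hooks $h_0,h_1$ in $Q\times[0,1]$, where $h_k$ has its ends on $Q\times\{k\}$, and $h_1$ lies in $Q\times[\frac78,1]$. Fix a homeomorphism $\omega$ of $Q\times[0,1]$, equal to the identity on the boundary, that slides the clasp so that $\omega h_0$ lies in $Q\times[0,\frac18]$. Replace $\tilde e_i$ by the two tubes $\tilde e_ih_0$ and $\tilde e_ih_1$. Inside $\tilde e_i$, replace $\Phi$ by $\tilde e_i'\omega\tilde e_i^{-1}$.

\emph{Joining.} At each site $1\leq i\leq g$ there are now the two ends of $\tilde e_ih_0$ and the two ends of $\tilde e_{i-1}h_1$. In the layer $-g-1\leq z\leq-g-\frac12$, attach a joint over the square of side $\frac12$ around the site. It connects one end of each tube, and carries the other two ends to the feet at the site $i$. The resulting tube is the new $e_i$. At the sites $0$ and $g+1$ there is only one tube, and we carry its ends to the feet by a trivial tangle. Finitely many fixed models suffice for these pieces. On this layer put $\Phi(x,z):=(\chi_{-g-1}x,z)$.

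Properties 2, 4 and 5 are clear. We check property 3. The new $e_i$ consists of $\tilde e_ih_0$, which lies in the old $e_i$ and its legs; of $\tilde e_{i-1}h_1$, which lies in the lower half of a leg ending at the site $i$; and of a joint. So it satisfies $|x_1-i|\leq2$. The new $e_i'$ consists of $\tilde e_{i-1}'\omega h_1$, which lies in the old $e'_{i-1}$ and its legs; of $\tilde e_i'\omega h_0$, which lies in the lower half of a leg ending at the site $i-g-1$; and of a joint. The old $e'_{i-1}$ stood at the site $i-1-g$. So the new $e_i'$ satisfies $|x_1-i+g+1|\leq2$.

Finally, let $K_g$ bound the distortion of the tubes $e_i,e'_i$ at stage $g$. Each new tube is a concatenation of boundedly many fixed models and of old tubes composed with fixed maps, so $K_{g+1}\leq CK_g$. The new $\Phi$ has distortion at most $CK_g^2$ inside the tubes $\tilde e_i$, and at most $\exp(C(g+1))$ in the rest of the new layers. Elsewhere it is unchanged. This proves property 1.
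\end{proof}

\section{Extension to the solid torus}\label{se:torus}

We now put a chain at each end of a long box, join the two chains by vertical strands, and reverse one of them. A shear then lowers the tube number $i$ by $i$ cells at the upper end and raises it by $j-i$ cells at the lower end. Every strand is thus $j$ cells shorter than the box.

\begin{proposition}\label{prop:round}
Let $j\geq2$ be even, and let $a,b\in\Z/L\Z$ divide the circle $\R/L\Z$ into two arcs of length at least $2j+20$. For every $c$ there is a system in $(T_L,\rho_c)$ with $\Lip\tau\leq C^jL^C$ and with the following properties. Each ring $e:T_{L'}\to T_L$ is associated with one of the two arcs, say $I$, with a $1$-Lipschitz map $\pi:\R/L'\Z\to I$, and with two of its own cells, called \emph{tips}, so that:
\begin{enumerate}
\item $L'\leq2|I|-2j$.
\item On each cell other than the tips, $e$ has distortion at most $Cj$ and $z(e(x,z))=\pi(z)$. The map $\pi$ sends these cells isometrically onto cells of $I$, covering each cell of $I$ at most twice.
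\item On the tips, $e$ has distortion at most $C^j$. There $\pi$ is constant, $|z(e(x,z))-\pi(z)|\leq C$, and $\pi(z)$ is within $j+C$ of $\{a,b\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Conjugate $\rho_c$ by a map $(x,z)\mapsto(x,z+t\beta(x))$, where $\beta=0$ on $\p Q$ and $\beta=1$ on $\frac12Q$. At a cost of $CL^2$ in the Lipschitz constant, we may then assume that the involution on $\frac12Q\times\R/L\Z$ is the reflection $\rho$ that exchanges $a$ and $b$. We work in this smaller solid torus, and rescale its cross-section to $P$. The rescaling has distortion $Cj$.

\emph{The symmetric position.} Write one of the two arcs as $[0,H]$. Take the box $P\times[1,H-1]$, and attach an arch at the site $0$ of each of its two bases. Do the same for the other arc. We choose the four arches symmetrically with respect to $\rho$, within distance $1$ of $a$ and $b$, so that the two arches at $a$ are clasped, and likewise those at $b$. The rest of the construction takes place separately in each box and its two arches.

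Apply Proposition \ref{prop:chain} with $g=j$. Compress $P\times[-j,0]$ onto the layer
\[
 P\times[H-\tfrac j2-6,\ H-\tfrac j2-5].
\]
Identify the arch of $R_j$ with the upper arch of the box, prolonged by two vertical legs down to this layer. Place the mirror image under $\rho$ at the lower end, and join corresponding feet by vertical strands. We obtain $j+1$ disjoint $\rho$-invariant solid tori. Each consists of two strands of length $H-j-12$ and of two copies of some $e_i$. We parametrize it equivariantly by $T_{L'}$, with $L'=2(H-j-12)+2$. The strands are parametrized by height, and each copy of $e_i$ by one cell. These two cells are the tips.

In either half of the solid torus, the arches with their legs form a pair of hooks. By Proposition \ref{prop:chain}(5) and Lemma \ref{le:taut}, the rings from both boxes form a taut tangle there.

\emph{Reversal.} We define a homeomorphism $\Psi_1$ supported at the lower end. First apply the mirror image of $\Phi$ to the lower layer and the prolonged lower arch. Then apply $\chi_j$ horizontally on $P\times[2,\frac j2+6]$, and interpolate to the identity through the maps $\chi_s$ on $P\times[1,2]$. On the plane $z=\frac j2+6$ these two maps cancel, by Proposition \ref{prop:chain}(4). So $\Psi_1$ extends by the identity.

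By Proposition \ref{prop:chain}(3), both tips of the ring number $i$ now meet their layers in the set $|x_1-i|\leq2$. The legs of the upper arch stand over the site $0$, and are entered only by rings with $i\leq2$. Between the heights $2$ and $\frac j2+5$, the legs of the lower arch stand over the site $j$. They are entered only by rings with $i\geq j-2$.

\emph{Shear.} Choose a $C$-Lipschitz function $o$ on $P$ with $|o|\leq\frac j2$ and $o=0$ on $\p P$. We require that $o=\frac j2-i$ on the square of side $\frac12$ around each site $0\leq i\leq j$, and that $|o(x)-(\frac j2-x_1)|\leq3$ on $[-2,j+2]\times[-1,1]$. On the vertical line over $x$, let $\Psi_2$ translate $[\frac j2+5,H-\frac j2-5]$ by $o(x)$, fix the complement of $(2,H-2)$, and be affine in between.

After $\Psi_2\Psi_1$, the strands of the ring number $i$ are vertical and run from the height $j-i+6$ to the height $H-i-6$. Its lower tip is within $C$ of the first height, and its upper tip is within $C$ of the second. This includes the parts in the arches, whose legs have been compressed to bounded height.

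Let $\Psi$ be the resulting homeomorphism for both boxes, and put $\tau:=\Psi\rho\Psi^{-1}$. The rings are the images under $\Psi$ of the symmetric ones. We let $\pi$ be the height on the strands, extended as a constant on each tip. The map $\Psi$ has distortion at most $C^j$, and it is a translation on each strand. The stated properties follow.
\end{proof}

\section{Construction of the involution}\label{se:involution}

A direct iteration of Proposition \ref{prop:round} would multiply the factors $C^j$. We avoid this by cutting each ring away from its bad cells. This remains possible until the length of the ring has dropped by a fixed proportion.

\begin{lemma}\label{le:phase}
There is an absolute constant $L_0$ such that, for $L\geq L_0$ and every $c$, there is a system in $(T_L,\rho_c)$ with the following properties. The Lipschitz constant of $\tau$ and the distortion of the rings are at most $\exp(C\sqrt L\log L)$. Each ring $e:T_{L'}\to T_L$ has $L'\leq\frac{399}{400}L$, and there is a $1$-Lipschitz map $\pi:\R/L'\Z\to\R/L\Z$ with $|z(e(x,z))-\pi(z)|\leq C$.
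\end{lemma}
\begin{proof}
Let $j$ be an even integer with $\sqrt L\leq j\leq\sqrt L+2$. We refine repeatedly by Proposition \ref{prop:round} with this $j$, and we leave a ring alone as soon as its length is at most $\frac{399}{400}L$. All cells of $T_L$ are \emph{good}. After a refinement, a cell is \emph{bad} if it is a tip or if it is mapped onto a bad cell; otherwise it is good.

Consider a ring of length $L'$ with $r$ bad cells. Give its circle the measure $\mu$ with density $1$ on the good cells and $1+j/4$ on the bad ones. Its total mass is $m=L'+jr/4$. We shall arrange that $m$ decreases by at least $j$ at each refinement. In particular, $m\leq L$.

Suppose $L'>\frac{399}{400}L$. Then $jr/4\leq L/400$. The points within $2j+1$ of a bad cell have total mass at most $5jr\leq L/20$, which is less than $m/2$. So there are two points outside this set that divide the circle into arcs of equal mass. Move them to the nearest integers $a$ and $b$. Then all cells within $2j$ of $a$ or $b$ are good. Each of the two arcs $I$ satisfies
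\[
 \mu(I)\leq \tfrac m2+2,\qquad |I|\geq \tfrac L3\geq 2j+20 .
\]
We refine with these $a$ and $b$. If $I$ contains $r_I$ bad cells, a new ring associated with $I$ has at most $2r_I+2$ bad cells. Its mass is therefore at most
\[
 2|I|-2j+\tfrac j4(2r_I+2)=2\mu(I)-\tfrac32j\leq m-j .
\]
Hence every branch of the process stops after at most $L/j$ refinements.

For $L_0$ large, the tips created in a refinement are mapped into good cells. By induction, after $n$ refinements the good cells have distortion at most $(Cj)^n$, and the bad cells at most $(Cj)^nC^j$. Let $\pi$ be the composition of the maps of Proposition \ref{prop:round}. The same induction shows that $z(e(x,z))=\pi(z)$ on the good cells, and that the error is at most $C$ on the bad ones. Since $n\leq L/j$, the bound on the distortion follows. The bound on $\Lip\tau$ follows from \eqref{eq:refine}.
\end{proof}

\begin{proposition}\label{prop:block}
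For $N\geq L_0$ and every $c$, there is a system in $(T_N,\rho_c)$ with $\Lip\tau\leq\exp(C\sqrt N\log N)$ such that each ring lies in at most $C\log N$ consecutive cells.
\end{proposition}
\begin{proof}
Refine by Lemma \ref{le:phase} until every ring has length less than $L_0$. After $n$ applications the length is at most $N_n:=(\frac{399}{400})^nN$, so each branch has at most $C\log N$ steps. The distortion of every ring is at most
\[
 \exp\Big(C\sum_n\sqrt{N_n}\log N\Big)\leq\exp(C\sqrt N\log N),
\]
and \eqref{eq:refine} bounds $\Lip\tau$. The maps $\pi$ are $1$-Lipschitz, so their errors add up to at most $C\log N$. Each final ring has length less than $L_0$, and hence lies in $C\log N$ consecutive cells.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:wild}]
Let $\s_0$ be the linear reflection, and take one ring $E:T_L\to S^3$ with $\s_0E=E\rho_0$. Suppose that we have a Lipschitz involution $\s_{k-1}$ and finitely many disjoint bi-Lipschitz rings $E$, equivariant in the same sense. Below, $K$ denotes constants that depend only on these data.

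For $N$ large, replace each ring by
\[
 E_N(x,z):=E(x/N,Lz/N),\qquad (x,z)\in T_N .
\]
This map is $K/N$-Lipschitz and has distortion at most $KN$. Refine each $E_N$ by Proposition \ref{prop:block}. We obtain an involution $\s_k$ and the rings of stage $k$. These rings have diameter at most $\e_k/3$, where $\e_k:=K N^{-1}\log N$, and
\[
 \Lip\s_k\leq KN^2\exp(C\sqrt N\log N).
\]
As $N\to\infty$, the logarithm of the right-hand side is $O(\e_k^{-1/2}|\log\e_k|^{3/2})$. So we can choose $N$ such that $\e_k<2^{-k}$ and
\begin{equation}\label{eq:choice}
 \log\frac{3\Lip\s_k}{\e_k}\leq\e_k^{-1/2}\log^2\e_k .
\end{equation}

All later involutions preserve each ring of stage $k$, and agree with $\s_k$ outside these rings. Hence $\s_k$ converges uniformly to a continuous involution $\s$, and $|\s x-\s_kx|\leq\e_k/3$ for all $x$. Consequently
\[
 |\s x-\s y|\leq \tfrac23\e_k+\Lip\s_k\,|x-y| .
\]
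Together with \eqref{eq:choice}, this gives the bound on $\l_\s(\e_k)$.

It remains to prove that $\s$ is wild. Each $\s_k$ is conjugate to $\s_0$. Let $U_k$ be one side of the fixed sphere of $\s_k$, minus the rings of stage $k$, where the sides are chosen so that $U_k\subset U_{k+1}$. Put $U:=\bigcup_kU_k$. A point that lies in a ring of every stage is fixed by $\s$. Therefore the complement of the fixed set of $\s$ is the disjoint union of the connected open sets $U$ and $\s U$.

The set $U_{k+1}$ is obtained from $U_k$ by attaching exteriors of taut tangles along their lateral annuli. These annuli are $\pi_1$-injective in the exteriors. They are also $\pi_1$-injective in $U_k$, since the meridian of an arc in a ball has infinite order in homology. By van Kampen's theorem, $\pi_1(U_k)\to\pi_1(U_{k+1})$ is injective. As $\pi_1(U_0)\neq1$, the set $U$ is not simply connected. On the other hand, if the fixed set of a smooth involution of $S^3$ separates, it is a smooth $2$-sphere by Smith theory, and both sides are balls. So $\s$ is wild.
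\end{proof}

\section{Estimates in the H\"older case}\label{se:holder}

In this section $\s$ is a reflection that is H\"older continuous of exponent $\a$, and
\[
 \theta:=3\a-2/\a>0 .
\]
Let $S$ be its fixed sphere, and let $U,V$ be the complementary domains, which $\s$ exchanges. We identify $S^3$ with $\R^3\cup\{\infty\}$, where $\infty\in V$, and put $d:=\dist(\cdot,S)$. The \emph{folding map} $r$ equals the identity on $\bar U$ and $\s$ on $\bar V$. It is $\a$-H\"older near $S$. Let $D$ be the unit square.

\subsection{Disjoint discs}

The following lemma keeps count of intersections in two standard constructions.

\begin{lemma}\label{le:dehn}
Let $\phi:D\times[0,1]\to\R^3$ be a piecewise affine embedding, let $D'$ be a collar of $\p D$ in $D$, and put $A:=\phi(\p D\times[0,1])$. Let $t_1<\cdots<t_k$, and let $\psi_i:D\to\R^3$ be piecewise affine maps in general position. Assume that $\psi_i=\phi(\cdot,t_i)$ on $D'$ and that $\psi_i(D\setminus D')$ misses $\phi(D'\times[0,1])$. Let $\Gamma$ be a finite graph that misses $\phi(D'\times[0,1])$ and is transverse to the $\psi_i$.

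Then any neighbourhood of $\bigcup\psi_i(D)$ contains disjoint embedded discs $E_1,\ldots,E_k$ such that $E_i$ agrees with $\psi_i$ near its boundary and meets $A$ only there. The union of the $E_i$ crosses each edge of $\Gamma$ at most twice as often as the $\psi_i$ do in total.
\end{lemma}
\begin{proof}
First apply Dehn's lemma to each $\psi_i$, following the proof by a tower of double covers \cite[Chapter 4]{Hempel}. The crossings with $\Gamma$ are nonsingular points of $\psi_i$. At each level of the tower, a thin regular neighbourhood of the lifted disc meets the preimage of $\Gamma$ in one short segment for each crossing. The disc found at the top lies in the boundary of this neighbourhood, so it meets each segment at most twice. In the descent, the double curves miss $\Gamma$, and they are removed by exchanging or discarding subsurfaces. No subsurface is duplicated. So we obtain embedded discs with at most twice the original crossings on each edge.

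Next we make them disjoint, adding one disc at a time to a disjoint family. The new disc meets the family in circles that miss $\Gamma$. In each of the two discs through such a circle, the circle has an inner and an outer side. Cut along all the circles, join the outer side in each disc to the inner side in the other, and round the corners. The result is an embedded surface.

Each piece has exactly one outer boundary circle. For the pieces that reach $A$, this circle lies on $A$. For any other piece, it is glued to an inner boundary circle of exactly one piece. Hence the pieces reached from a given circle on $A$ are arranged as a finite tree, and their union is a disc. We discard the other components. No crossings with $\Gamma$ have been added.
\end{proof}

\subsection{Piecewise affine approximation of folded discs}

Fix a Whitney triangulation $\mathcal W$ of $U$. Its simplices have uniformly bounded shape, and diameters comparable to $d$ and less than $d/10$. For some $c_0>0$, every ball $B(x,c_0d(x))$ with $x\in U$ lies in an open vertex star. We use the dual cell decomposition of $\mathcal W$. Its edges meet the $2$-skeleton of $\mathcal W$ only at barycentres of faces.

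\begin{lemma}\label{le:count}
Let $\phi:D\times[0,1]\to\R^3$ be a piecewise affine embedding with image near $S$, and let $d_0>0$. There are maps $\psi_t:D\to\bar U$, for $t\in[0,1]$, with the following properties.
\begin{enumerate}
\item Writing $u_t:=r\phi(\cdot,t)$, we have $|\psi_t-u_t|\leq\frac15 d(u_t)$, and $\psi_t=u_t$ where $d(u_t)\geq2d_0$.
\item Let $e$ be a dual edge at distance $s\leq d_0/4$ from $S$. Then $\psi_t$ is transverse to $e$ and crosses it at most $n_e(t)$ times, where
\[
 \int_0^1n_e(t)\,dt\leq Ks^{\theta}
\]
and $K$ depends only on $\s$, $\phi$ and $\mathcal W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h:=c_1d(u_t)^{1/\a}$, with $c_1$ small. The maps $u_t$ are uniformly $\a$-H\"older. Hence $h$ changes by a factor of at most $2$ on each ball $B(y,10h(y))$, and $u_t$ maps this ball into an open vertex star of $\mathcal W$. The dyadic Whitney construction gives a locally finite triangulation of $\{h>0\}\subset D$ by triangles of diameter at most $h$ and area at least $c_2h^2$.

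Let $v_t$ be a simplicial approximation of $u_t$ on this triangulation. At each point, $u_t$ and $v_t$ lie in a common simplex of $\mathcal W$. Let $\psi_t$ equal $v_t$ where $0<d(u_t)\leq d_0$, and $u_t$ where $d(u_t)=0$ or $d(u_t)\geq2d_0$. Interpolate linearly in between. This map is continuous and satisfies property 1.

The crossings with $e$ correspond to the triangles mapped onto the face dual to $e$. Each has area at least $c_3s^{2/\a}$, and is sent by $u_t$ into a fixed ball $B$ of radius comparable to $s$. So we may take
\[
 n_e(t):=c_3^{-1}s^{-2/\a}\area\big(u_t^{-1}(B)\big).
\]
The set $r^{-1}(B)$ is contained in $B\cup\s B$, which has volume $O(s^{3\a})$. As $\phi$ is bi-Lipschitz, Fubini's theorem gives $\int n_e\leq Ks^{3\a-2/\a}$.
\end{proof}

\subsection{Tameness}

\begin{proposition}\label{prop:loop}
For each $\e>0$ there is $\eta>0$ with the following property. If a polygonal simple closed curve $m\subset U$ bounds an embedded polyhedral disc of diameter less than $\eta$, then $m$ is null-homotopic in a subset of $U$ of diameter less than $\e$.
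\end{proposition}
\begin{proof}
Below, \emph{small} means of diameter tending to $0$ with $\eta$. We may assume that the disc meets $S$. By Tietze's theorem, its part in $\bar V$ can be redefined as a map into a small disc of $S$. This gives a small singular disc in $\bar U$ with no singularities near $m$. By Dehn's lemma, $m$ bounds a small embedded polyhedral disc that misses $\s m\subset V$.

Thicken this disc to an embedding $\phi:D\times[0,1]\to\R^3$. We may assume that, for a collar $D'$, the set $A':=\phi(D'\times[0,1])$ lies in $U$, and that the image of $\phi$ misses $\s A'$. Put $A:=\phi(\p D\times[0,1])$. Apply Lemma \ref{le:count} with $3d_0<\dist(A',S)$. Then $\psi_t=\phi(\cdot,t)$ on $D'$, the set $\psi_t(D\setminus D')$ misses $A'$, and $\bigcup_t\psi_t(D)$ is small.

Let $\d$ be much smaller than $d_0$. Let $Z$ be the union of the dual $3$-cells of the vertices of $\mathcal W$ with $d\geq\d$. It is a compact subset of $U$, and its frontier $\Sigma$ is a finite union of dual $2$-cells. For each dual edge $e\subset\Sigma$, take a shortest segment from $e$ to a point $y_e\in S$. Following this segment, we find an infinite path $\gamma_e$ of dual edges that starts with $e$ and converges to $y_e$. It stays where $d=O(\d)$, and has boundedly many edges at each dyadic distance from $S$. By Lemma \ref{le:count}, the number of crossings of $\psi_t$ with $\gamma_e$ is bounded by a function of $t$ whose integral is $O(\d^\theta)$. Fix $\d$ so that these integrals are less than $1/20$.

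There are finitely many edges $e\subset\Sigma$. By the law of large numbers, we can choose $k\geq10$ and $t_1<\cdots<t_k$ so that the maps $\psi_{t_i}$ cross each $\gamma_e$ at most $k/10$ times in total. We can also require that their images miss the points $y_e$, since each $y_e$ lies on at most one of the discs $\phi(D,t)$.

Fix a point $q\in V\cap\R^3$. Stop each $\gamma_e$ very close to $y_e$, continue it by a short segment into $V$, and then inside $V$ to $q$. This adds no crossings, and the resulting paths form a finite graph that misses $A'$. Approximate the $\psi_{t_i}$ by piecewise affine maps in general position with the same numbers of crossings, and apply Lemma \ref{le:dehn}. We obtain disjoint small discs $E_1,\ldots,E_k$, with boundaries on $A$, that cross each path $\gamma_e$ at most $k/5$ times in total.

Orient these discs so that their boundaries are parallel. A closed curve in $\R^3\setminus A$ has the same intersection number with each of them. So counting signed crossings along paths from $q$ defines a locally constant function
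\[
 \nu:\R^3\setminus\Big(A\cup\bigcup_iE_i\Big)\to\Z/k\Z .
\]
Near $A$ the discs are parallel and are met in order. Hence $\nu$ takes the values $i_0+i-1$ and $i_0+i$ on the two sides of $E_i$, for some constant $i_0$. It follows that, for some $i$, every path in $\R^3\setminus A$ from $E_i$ to $q$ crosses the discs at least $k/2-2$ times. As $k/2-2>k/5$, this disc $E_i$ misses every dual edge of $\Sigma$.

Make $E_i$ transverse to $\Sigma$. Each circle of $E_i\cap\Sigma$ lies in the interior of a dual $2$-cell, and can be contracted there. Capping off the outermost circles, we obtain a small singular disc in $Z\subset U$ bounded by $\p E_i$. This curve is homotopic to $m$ in $A$.
\end{proof}

We need two classical results. The first is due to Bing \cite{Bing61}: a $2$-sphere in $\R^3$ is tame if both complementary domains are uniformly locally simply connected. The second is due to McMillan \cite{McMillan}: given a $2$-sphere $S\subset\R^3$ and $\eta>0$, there are an embedding $h:S\times[0,1]\to\R^3$ with polyhedral image and $|h(x,t)-x|<\eta$, and finitely many disjoint polyhedral handlebodies of diameter less than $\eta$, such that each handlebody meets the image of $h$ exactly in a disc of its boundary, and $S$ lies in the interior of the union of all these sets.

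\begin{proof}[Proof of Theorem \ref{th:tame}]
Let $\gamma$ be a small loop in $U$. Apply McMillan's theorem with $\eta$ much smaller than the diameter of $\gamma$ and than its distance to $S$. Let $B$ be the ball bounded by the inner boundary sphere of the image of $h$, and let $Y$ be the closure of $B$ minus the handlebodies. The set $Y$ is connected, contains $\gamma$ and misses $S$. So $Y\subset U$.

The loop $\gamma$ bounds a small singular disc in $\R^3$. By Tietze's theorem, its part outside $B$ can be redefined as a map into a small disc of $\p B$. This disc can be taken small uniformly in $\eta$, since $\p B$ is the image of $S$ under a homeomorphism that moves points by less than $\eta$. Now make the singular disc transverse to spines of the handlebodies, and push it out of them except for meridian discs. We find that $\gamma$, together with finitely many meridians, bounds a small punctured disc in $Y$. By Proposition \ref{prop:loop}, each meridian is null-homotopic in a small subset of $U$. Hence so is $\gamma$.

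Thus $U$ is uniformly locally simply connected, and so is $V=\s U$. By Bing's theorem $S$ is tame, so $\bar U$ is a closed ball. A homeomorphism from $\bar U$ onto a hemisphere extends equivariantly to a conjugacy between $\s$ and the linear reflection.
\end{proof}

We end with some comments on the scope of these results.

Since $\l_\s$ is monotone, the involution of Theorem \ref{th:wild} is subexponential on all the ranges $\e_k\leq\e\leq\e_k^{\beta}$, for any fixed $\beta>1/2$. Our estimates give nothing just below $\e_k$. The tips in Proposition \ref{prop:round} have small diameter, but their length may be exponential in $j$. At the next stage this length enters the constant $K$, and forces $\e_{k+1}$ to be extremely small. So the construction does not contradict \eqref{eq:gap}. It does show that a proof of \eqref{eq:gap} cannot examine one scale at a time.

We do not know whether the exponent $1/2$ in Theorem \ref{th:wild} is optimal. We see no reason for the exponent $\sqrt{2/3}$ in Theorem \ref{th:tame} to be optimal, and \eqref{eq:gap} predicts that every positive exponent suffices.

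\begin{thebibliography}{99}

\bibitem{Alford} W. R. Alford, Uncountably many different involutions of $S^3$, Proc. Amer. Math. Soc. 17 (1966), 186--196.

\bibitem{BM} J. C. Bellido and C. Mora-Corral, Approximation of H\"older continuous homeomorphisms by piecewise affine homeomorphisms, Houston J. Math. 37 (2011), 449--500.

\bibitem{Bing52} R. H. Bing, A homeomorphism between the $3$-sphere and the sum of two solid horned spheres, Ann. of Math. 56 (1952), 354--362.

\bibitem{Bing61} R. H. Bing, A surface is tame if its complement is $1$-ULC, Trans. Amer. Math. Soc. 101 (1961), 294--305.

\bibitem{FS} M. Freedman and M. Starbird, The geometry of the Bing involution, arXiv:2209.07597.

\bibitem{Hempel} J. Hempel, \emph{$3$-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem{Lickorish} W. B. R. Lickorish, Prime knots and tangles, Trans. Amer. Math. Soc. 267 (1981), 321--332.

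\bibitem{McMillan} D. R. McMillan, Jr., Neighborhoods of surfaces in $3$-manifolds, Michigan Math. J. 14 (1967), 161--170.

\bibitem{MY} W. H. Meeks III and S.-T. Yau, The equivariant Dehn's lemma and loop theorem, Comment. Math. Helv. 56 (1981), 225--239.

\bibitem{MZ} D. Montgomery and L. Zippin, Examples of transformation groups, Proc. Amer. Math. Soc. 5 (1954), 460--465.

\bibitem{OP} J. Onninen and P. Pankka, Bing meets Sobolev, arXiv preprint, 2019.

\end{thebibliography}

\end{document}
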